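\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}

\begin{document}
\title{The Koml\'os problem without additivity: signed hypercubes, commutator estimates and partial colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Koml\'os discrepancy problem for nonlinear maps. Let $F:\{-1,1\}^n\to\R^m$ be odd, and suppose that changing one sign moves $F$ by at most $1$ in the Euclidean norm. The previous bounds for $\min_x\|F(x)\|_\infty$ under this hypothesis are polynomial in $n$ or $m$. We prove the following.
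\begin{enumerate}[(1)]
\item Some vertex satisfies $\|F(x)\|_\infty\le(2+\log(n+1))^{3/2}$, whatever the value of $m$. For integer-valued maps with bounded steps, the bound is $O(\log n)$. Thus arbitrary set functions whose marginals satisfy the Koml\'os condition have polylogarithmic discrepancy.
\item A constant bound holds for partial colorings. The multilinear extension of $F$ has sup norm at most $e/(2\varepsilon)$ at some point with at most $\varepsilon n$ fractional coordinates.
\end{enumerate}
We do not decide whether a constant bound holds for full colorings.
\end{abstract}

\tableofcontents

\section{Introduction}

In the early 1980s, Koml\'os asked whether any vectors $w_1,\dots,w_n\in\R^m$ of Euclidean norm at most $1$ admit signs $x_j\in\{-1,1\}$ with $\|\sum_jx_jw_j\|_\infty=O(1)$. Spencer \cite{Spencer} proved the bound $O(\log n)$ by partial coloring, and Banaszczyk \cite{Banaszczyk} proved $O(\sqrt{\log n})$. A constant bound was recently obtained by Guo, Fang and Lu \cite{GFL}, and an elementary proof was then given by Karingula and Lovett \cite{KL}. All these arguments use the linearity of the map $x\mapsto\sum_jx_jw_j$.

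\vspace{0.2cm}

Many quantities that one would like to balance are not linear. Motivated by fair division, Dupr\'e la Tour and Fujii \cite{DF} and Hollender, Manurangsi, Meka and Suksompong \cite{HMMS} introduced the discrepancy of arbitrary set functions. For $m$ functions with marginals in $[-1,1]$, they proved the bound $O(\sqrt{m\log m})$. Rocha Avila, Rohwedder and Wennmann \cite{RRW} treated coverage functions under a sparsity condition of Beck--Fiala type \cite{BF}. They point out that the classical tools, including partial coloring, do not carry over to general non-additive functions. In this paper we ask how much of the Koml\'os bound survives when additivity is dropped altogether.

\vspace{0.2cm}

Let $Q_n=\{-1,1\}^n$, and let $x^j$ be the vertex obtained from $x$ by changing the $j$-th sign. A map $F:Q_n\to\R^m$ is \emph{odd} if $F(-x)=-F(x)$. We put
\[
\Lip(F)=\max_{x,j}\|F(x)-F(x^j)\|_2,\qquad \ell_n=2+\log(n+1),
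\]
where logarithms are natural.

\begin{defn}[nonlinear Koml\'os number]
Let $K(n)$ be the supremum of $\min_{x\in Q_n}\|F(x)\|_\infty$ over all $m$ and all odd maps $F:Q_n\to\R^m$ with $\Lip(F)\le1$.
\end{defn}

For linear maps this is the problem of Koml\'os, up to a factor $2$. In general, the vector $F(x)-F(x^j)$ depends on $x$. Even the set of coordinates on which the $j$-th sign acts may change from vertex to vertex.

Enflo's inequality \cite{Enflo} gives $K(n)\le\sqrt n/2$. Eskenazis \cite{Eskenazis} combined such inequalities with the Borsuk--Ulam theorem, and his argument gives a vertex with $\|F(x)\|_2=O(\sqrt{\min\{n,m\}})$. We know of no earlier bound on $K(n)$ of smaller order than $\sqrt n$.

\vspace{0.16cm}

\textbf{Bounds for full colorings}

Our main result shows that nonlinearity costs at most a polylogarithmic factor.

\begin{theorem}[Section \ref{sec:full}]\label{thm:main}
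Let $F:Q_n\to\R^m$ be odd with $\Lip(F)\le1$. Then there exists $x\in Q_n$ such that
\[
\sum_{i=1}^m\sinh^2\Big(\frac{F_i(x)}{2\sqrt{\ell_n}}\Big)\le n+1 .
\]
In particular $\|F(x)\|_\infty\le\ell_n^{3/2}$, and hence $K(n)\le(2+\log(n+1))^{3/2}$.
\end{theorem}

For maps that count combinatorial objects, one logarithm suffices.

\begin{theorem}[Section \ref{sec:full}]\label{thm:integer}
Let $q$ be a positive integer, and let $F:Q_n\to\Z^m$ be odd with $\|F(x)-F(x^j)\|_1\le q$ for all $x$ and $j$. Then $\|F(x)\|_\infty\le q^{3/2}\ell_n$ for some $x\in Q_n$.
\end{theorem}

These bounds fall short of the constant that holds in the linear case. We do not know whether $K(n)$ is bounded, and our proofs do not give an efficient algorithm.

\begin{example}
Oddness cannot be replaced by the condition that $F$ has mean zero. For $n\ge2$, let $G(x)=\frac{\sqrt n}{4}\exp\big(\frac{2\ii}{\sqrt n}\sum_jx_j\big)\in\C=\R^2$. Then $\Lip(G)\le1$, and the mean of $G$ has modulus $\frac{\sqrt n}{4}\cos^n(2/\sqrt n)\le e^{-2}\frac{\sqrt n}{4}$. After the mean is subtracted, the norm is of order $\sqrt n$ at every vertex.
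\end{example}

\vspace{0.16cm}

\textbf{Connections with signed hypercubes and index theory}

Huang \cite{Huang} proved the Sensitivity Conjecture by means of a signed adjacency matrix of $Q_n$ whose square is scalar. Its relation to exterior and Clifford algebras was explained in \cite{Karasev,Mathews}. We use the version with one weight $a_j$ for each direction, whose square is $\sum_ja_j^2$; see \cite{Mathews} and \cite[Section 4.4]{JZ}.

As the weight vector runs over the unit sphere, these matrices form a topologically nontrivial family. This turns the discrete problem into a continuous eigenvalue problem that always has a solution (Theorem \ref{thm:eigenpair}). The eigenvalue bounds the discrepancy, and it is in turn bounded by a commutator.

Playing a Bott class against a small commutator is a familiar idea for almost commuting matrices \cite{EL} and for Dirac operators with potentials \cite{WXY}. The estimate needed here is a Bernstein-type inequality for maps into Euclidean spaces of arbitrary dimension (Theorem \ref{thm:commutator}).

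\vspace{0.16cm}

\textbf{Connections with partial colorings and waist inequalities}

The multilinear extension of $F$ is
\[
F^M(p)=\sum_{x\in Q_n}F(x)\prod_{j=1}^n\frac{1+p_jx_j}{2},\qquad p\in[-1,1]^n .
\]
A coordinate $p_j$ is called \emph{fractional} if $|p_j|<1$.

\begin{theorem}[Section \ref{sec:partial}]\label{thm:partial}
Let $F:Q_n\to\R^m$ be odd with $\Lip(F)\le1$, and let $0<\varepsilon<1$. Then there exists $p\in[-1,1]^n$ with at most $\varepsilon n$ fractional coordinates such that $\|F^M(p)\|_\infty\le e/(2\varepsilon)$.
\end{theorem}

So the partial coloring lemma for the Koml\'os problem holds without linearity. It cannot be iterated, because the restriction of $F$ to a face is no longer odd. For this reason Theorem \ref{thm:main} needs a different proof.

Theorem \ref{thm:partial} rests on a nonlinear form of Vaaler's cube slicing theorem \cite{Vaaler}. That form is a variant of Gromov's waist inequality \cite{Gromov}, transported from Gauss space to the cube as in Klartag's work \cite{Klartag}.

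\vspace{0.16cm}

\textbf{Applications to consensus halving and to graphs}

In Section \ref{sec:applications} we restate the results for set functions. We also show that the edges of any graph can be split into two parts in which every connected graph occurs almost equally often as a component.

\section{Spectral theory for weighted signed hypercubes}

\textbf{Throughout this section, $n$ is odd.} We identify a function on $Q_n$ with the corresponding diagonal operator on $\ell^2(Q_n)$, and we write $[A,B]=AB-BA$. Operators on $\ell^2(Q_n)$ also act on $\ell^2(Q_n)\otimes\C^d$, through the first factor.

\begin{defn}[weighted signed hypercube]
For $1\le j\le n$ and a unit vector $a\in\mathbb S^{n-1}\subset\R^n$, let
\[
(A_ju)(x)=x_1\cdots x_{j-1}\,u(x^j),\qquad H_a=\sum_{j=1}^na_jA_j,\qquad \omega=\ii^{(n-1)/2}A_1\cdots A_n .
\]
\end{defn}

We shall use the following elementary facts.
\begin{itemize}
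\item The $A_j$ are real symmetric involutions, and $A_jA_k=-A_kA_j$ for $j\ne k$. Hence $H_a^2=I$.
\item Since $n$ is odd, $\omega$ is a Hermitian involution that commutes with every $A_j$.
\item The number $(\omega u)(x)$ is a unimodular multiple of $u(-x)$, with a factor independent of $u$. Hence $\omega$ commutes with even functions and anticommutes with odd functions.
\item For a scalar or matrix valued kernel $M(x,y)$, let $M\circ H_a$ be the operator with entries $M(x,y)H_a(x,y)$. Each $M\circ A_j$ has at most one nonzero block in every row and column. Since $\sum_j|a_j|\le\sqrt n$, this gives
\begin{equation}\label{eq:crude}
\|M\circ H_a\|\le\sqrt n\,\max_{x,j}\|M(x,x^j)\| .
\end{equation}
\end{itemize}

\subsection{Existence of an eigenpair}

The first lemma is the classical description of the Bott class by Clifford modules \cite{ABS}. We include the computation.

\begin{lemma}\label{lem:bott}
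For every $d\ge1$, the map $a\mapsto\omega H_a$ from $\mathbb S^{n-1}$ to the invertible Hermitian operators on $\ell^2(Q_n)\otimes\C^d$ is not homotopic to a constant map.
\end{lemma}

\begin{proof}
Write $n=2r+1$ and $B_j=\omega A_j$, so that $B(a):=\omega H_a=\sum_ja_jB_j$. The $B_j$ are anticommuting Hermitian involutions, and
\[
B_1\cdots B_n=\ii^{-r}\omega^{n+1}=\ii^{-r}I .
\]
If $n=1$, then $B(\pm1)=\pm I$, and these two operators have different signatures.

Let $r\ge1$. The positive spectral subspaces of a continuous family of invertible Hermitian operators form a vector bundle, and homotopic families give isomorphic bundles. For our family the spectral projection is $P=(I+B)/2$. By Chern--Weil theory, the integral of $\tr\big(P(dP)^{2r}\big)$ over $\mathbb S^{2r}$ vanishes if the bundle is trivial.

The form $\tr\big((dB)^{2r}\big)$ is exact. Moreover,
\[
(dB)^{2r}=(2r)!\sum_kB_1\cdots\widehat{B_k}\cdots B_n\;da_1\wedge\cdots\widehat{da_k}\cdots\wedge da_n ,
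\]
and $B_1\cdots\widehat{B_k}\cdots B_n=(-1)^{k-1}\ii^{-r}B_k$. Since $\tr(B_jB_k)=2^nd\,\delta_{jk}$, we obtain
\[
\tr\big(B(dB)^{2r}\big)=(2r)!\,\ii^{-r}2^nd\sum_k(-1)^{k-1}a_k\,da_1\wedge\cdots\widehat{da_k}\cdots\wedge da_n .
\]
This is a nonzero multiple of the volume form of the sphere. Hence the bundle is nontrivial.
\end{proof}

\begin{theorem}\label{thm:eigenpair}
Let $\Psi$ be an odd map from $Q_n$ to the Hermitian $d\times d$ matrices, viewed as a block diagonal operator on $\ell^2(Q_n)\otimes\C^d$. Then there exist $a\in\mathbb S^{n-1}$, a unit vector $u$ and a number $c\ge0$ with $\Psi u=c\,\omega H_au$. They satisfy
\begin{equation}\label{eq:eigen}
\|\Psi u\|=c\qquad\text{and}\qquad\langle\omega u,[H_a,\Psi]u\rangle=2c .
\end{equation}
\end{theorem}

\begin{proof}
The Hermitian operators $(1-s)\omega H_a-s\Psi$, $0\le s\le1$, join the map of Lemma \ref{lem:bott} to a constant map. So one of them annihilates a unit vector $u$. Here $s>0$, because $\omega H_a$ is unitary. With $c=(1-s)/s$ we get $\Psi u=c\,\omega H_au$, and thus $\|\Psi u\|=c$.

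Since $\Psi$ is odd, $\Psi\omega=-\omega\Psi$. Therefore $\omega[H_a,\Psi]=(\omega H_a)\Psi+\Psi(\omega H_a)$, and
\[
\langle\omega u,[H_a,\Psi]u\rangle=2\operatorname{Re}\langle\omega H_au,\Psi u\rangle=2c .\qedhere
\]
\end{proof}

\subsection{Commutator estimates for vector-valued maps}

\begin{defn}[commutator seminorm]
For $G=(G_1,\dots,G_N):Q_n\to\R^N$, let $|G|_*$ be the least nonnegative number such that
\begin{equation}\label{eq:seminorm}
\sum_{i=1}^N\|[H_a,G_i]u\|^2\le|G|_*^2\,\|u\|^2
\end{equation}
for all $a\in\mathbb S^{n-1}$ and all $u\in\ell^2(Q_n)$.
\end{defn}

By summing over components, \eqref{eq:seminorm} also holds for $u\in\ell^2(Q_n)\otimes\C^d$. An estimate that ignores the signs in $H_a$ gives only $|G|_*\le\sqrt n\Lip(G)$. The identity $H_a^2=I$ gives much more.

\begin{theorem}\label{thm:commutator}
Let $G:Q_n\to\R^N$ be any map.
\begin{enumerate}[(a)]
\item We have $|G|_*\le2\sqrt{2+\log n}\,\Lip(G)$.
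\item If $\|G(x)-G(x^j)\|_2^2\in\{0,1,\dots,q\}$ for all $x$ and $j$, then $|G|_*\le\sqrt2\,q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $a$, and write $H=H_a$ and $D(x,y)=\|G(x)-G(y)\|_2^2$. We start with two claims.

\begin{enumerate}[{Claim} 1.]
\item $\sum_i\|[H,G_i]u\|^2\le\|D\circ H\|\,\|u\|^2$.

Proof: For a real function $f$, the operator $R=f^2H-2fHf+Hf^2$ has entries $(f(x)-f(y))^2H(x,y)$. Using $H^2=I$, we find
\[
[H,f]^*[H,f]=f^2+Hf^2H-fHfH-HfHf=\tfrac12(HR+RH).
\]
Summing over $f=G_1,\dots,G_N$ gives
\[
\sum_i[H,G_i]^*[H,G_i]=\tfrac12\big(H(D\circ H)+(D\circ H)H\big),
\]
and $\|H\|=1$.

\item $\|e^{-z^2D}\circ H\|\le1$ for every real $z$, where the exponential is taken entrywise.

Proof: Let $g$ be a standard Gaussian vector in $\R^N$, and let $V_g$ be the diagonal unitary operator with entries $\exp(\ii\sqrt2\,z\langle g,G(x)\rangle)$. Then $e^{-z^2D}\circ H=\mathbb E\,V_g^*HV_g$.
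\end{enumerate}

For (a), we may assume that $\Lip(G)\le1$, so that $0\le D\le1$ on the edges of the cube. Fix unit vectors $u,v$, and consider the entire function
\[
h(z)=\langle v,(e^{-z^2D}\circ H)u\rangle ,
\]
the inner product being linear in its second argument. By Claim 2, $|h|\le1$ on the real axis.

Put $b=(1+\frac12\log n)^{1/2}\ge1$. If $|\operatorname{Im}z|\le b$, then $\operatorname{Re}z^2\ge-b^2$, and \eqref{eq:crude} gives $|h(z)|\le\sqrt n\,e^{b^2}\le e^{2b^2}$. Hadamard's three-lines theorem, applied above and below the real axis, now yields
\[
|h(z)|\le e^{2b|\operatorname{Im}z|}\qquad\text{for }|\operatorname{Im}z|\le b .
\]
In particular, $|h|\le e^2$ on the circle $|z|=1/b$. The coefficient of $z^2$ in $h$ is $-\langle v,(D\circ H)u\rangle$. Hence Cauchy's estimate gives
\[
\|D\circ H\|\le e^2b^2\le4(2+\log n),
\]
and (a) follows from Claim 1.

For (b), let $u$ be a real unit vector. Then $p(s)=\langle u,(s^D\circ H)u\rangle$ is a real polynomial of degree at most $q$. By Claim 2, $|p|\le1$ on $[0,1]$. Markov's inequality \cite{BE} states that such a polynomial satisfies $|p'|\le2q^2$ on $[0,1]$. Now $p'(1)=\langle u,(D\circ H)u\rangle$, and $D\circ H$ is real symmetric. Thus $\|D\circ H\|\le2q^2$, and (b) follows from Claim 1.
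\end{proof}

\section{Discrepancy of odd maps}

\subsection{Full colorings}\label{sec:full}

For $F:Q_n\to\R^m$ and $\xi>0$, define $E_\xi F:Q_n\to\R^{2m}$ by
\[
E_\xi F=\big(\cos(\xi F_i),\,\sin(\xi F_i)\big)_{i=1}^m .
\]
Theorems \ref{thm:main} and \ref{thm:integer} both follow from the next statement.

\begin{pro}\label{pro:main}
Let $n$ be odd, let $F:Q_n\to\R^m$ be odd, and let $\kappa>0$. Suppose that $\Lip(F)\le\kappa$, and that $|E_\xi F|_*\le\kappa\xi$ for all $\xi>0$. Then there exists $x\in Q_n$ with
\[
\sum_{i=1}^m\sinh^2\big(F_i(x)/\kappa\big)\le n .
\]
This vertex satisfies $\|F(x)\|_\infty\le\frac\kappa2(2+\log n)$.
\end{pro}

\begin{proof}
Replacing $F$ by $F/\kappa$, we may assume that $\kappa=1$. Choose anticommuting Hermitian involutions $\gamma_1,\dots,\gamma_m$ on some $\C^d$, for instance the matrices $A_j$ of the cube $Q_m$. For every $y\in\R^m$ we have $(\sum_iy_i\gamma_i)^2=\|y\|_2^2I$.

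Apply Theorem \ref{thm:eigenpair} to the odd map
\[
\Psi(x)=\sum_{i=1}^m\sinh(F_i(x))\,\gamma_i ,
\]
and let $a$, $u$ and $c$ be as in that theorem. Write $H=H_a$. By \eqref{eq:eigen},
\begin{equation}\label{eq:c}
c^2=\|\Psi u\|^2=\sum_{x\in Q_n}\|u(x)\|^2\sum_{i=1}^m\sinh^2F_i(x).
\end{equation}
Since $\sum_x\|u(x)\|^2=1$, it suffices to prove that $c\le\sqrt n$.

Let $W_i=\cosh F_i-1$, and let $T_i$ be the real antisymmetric matrix
\[
T_i(x,y)=\tanh\Big(\frac{F_i(y)-F_i(x)}2\Big)H(x,y).
\]
The identity $\sinh\beta-\sinh\alpha=(\cosh\alpha+\cosh\beta)\tanh\frac{\beta-\alpha}2$ gives
\begin{equation}\label{eq:split}
[H,\Psi]=\sum_i\big(2T_i+W_iT_i+T_iW_i\big)\otimes\gamma_i .
\end{equation}
We estimate the ingredients of \eqref{eq:split} in three claims.

\begin{enumerate}[{Claim} 1.]
\item $\|\sum_iT_i\otimes\gamma_i\|\le\sqrt n/2$.

Proof: For adjacent $x$ and $y$, the matrix $\sum_i\tanh\big(\frac{F_i(y)-F_i(x)}2\big)\gamma_i$ has norm at most $\frac12\|F(y)-F(x)\|_2\le\frac12$. Now use \eqref{eq:crude}.

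\item $\sum_i\|W_i\omega u\|^2=\sum_i\|W_iu\|^2\le c^2$.

Proof: The function $W_i$ is even, so it commutes with the unitary operator $\omega$. The inequality follows from \eqref{eq:c} and $0\le\cosh t-1\le|\sinh t|$.

\item $\sum_i\|T_iv\|^2\le\frac14$ for every unit vector $v\in\ell^2(Q_n)\otimes\C^d$.

Proof: Let $S_{i,\xi}$ be the matrix with entries $\sin\big(\xi(F_i(y)-F_i(x))\big)H(x,y)$. By the addition formula,
\[
S_{i,\xi}=\cos(\xi F_i)\,[H,\sin(\xi F_i)]-\sin(\xi F_i)\,[H,\cos(\xi F_i)] .
\]
The Cauchy--Schwarz inequality at each vertex gives
\[
\sum_i\|S_{i,\xi}v\|^2\le\sum_i\Big(\|[H,\sin(\xi F_i)]v\|^2+\|[H,\cos(\xi F_i)]v\|^2\Big)\le|E_\xi F|_*^2\le\xi^2 .
\]
We now use the classical integrals
\[
\tanh\frac t2=\int_0^\infty\frac{2\sin(\xi t)}{\sinh(\pi\xi)}\,d\xi\quad(t\in\R),\qquad\int_0^\infty\frac{2\xi}{\sinh(\pi\xi)}\,d\xi=\frac12 .
\]
The first one shows that $T_i=\int_0^\infty\frac{2S_{i,\xi}}{\sinh(\pi\xi)}\,d\xi$. By Minkowski's inequality and the second one, $\big(\sum_i\|T_iv\|^2\big)^{1/2}\le\frac12$.
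\end{enumerate}

Insert \eqref{eq:split} into \eqref{eq:eigen}, and apply Claim 3 with $v=u$ and with $v=\omega u$. By the Cauchy--Schwarz inequality,
\begin{align*}
2c&\le2\Big\|\sum_iT_i\otimes\gamma_i\Big\|+\sum_i\|W_i\omega u\|\,\|T_iu\|+\sum_i\|T_i\omega u\|\,\|W_iu\|\\
&\le\sqrt n+\frac c2+\frac c2 .
\end{align*}
Hence $c\le\sqrt n$. The last assertion of the proposition follows from
\[
\operatorname{arsinh}\sqrt n\le\tfrac12\log n+\log(1+\sqrt2)\le\tfrac12(2+\log n).\qedhere
\]
\end{proof}

If $n$ is even, we regard $F$ as a map on $Q_{n+1}$ that ignores the last sign. This preserves oddness and the bounds on the steps. So in the next two proofs we work on a cube of odd dimension $n'\le n+1$, and $2+\log n'\le\ell_n$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The curve $t\mapsto(\cos\xi t,\sin\xi t)$ is $\xi$-Lipschitz, so $\Lip(E_\xi F)\le\xi$. By Theorem \ref{thm:commutator}(a), $|E_\xi F|_*\le2\sqrt{\ell_n}\,\xi$. Apply Proposition \ref{pro:main} with $\kappa=2\sqrt{\ell_n}$.
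\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integer}]
For $k\in\Z$, let $\chi_{ik}$ be the indicator function of $\{F_i\ge k\}$. Only finitely many of these functions are nonconstant, and we collect those into a map $\chi$. Then
\[
\|\chi(x)-\chi(y)\|_2^2=\|F(x)-F(y)\|_1 .
\]
Hence $|\chi|_*^2\le2q^2$ by Theorem \ref{thm:commutator}(b).

For every $\varphi:\Z\to\R$ we have
\[
[H_a,\varphi(F_i)]=\sum_k\big(\varphi(k)-\varphi(k-1)\big)[H_a,\chi_{ik}] .
\]
At a given vertex $x$, the value $([H_a,\chi_{ik}]u)(x)$ vanishes unless $F_i(x)-q<k\le F_i(x)+q$. This leaves $2q$ values of $k$.

Take $\varphi(k)=\cos\xi k$ and $\varphi(k)=\sin\xi k$. For each $k$, the squares of the two increments add up to at most $\xi^2$. The Cauchy--Schwarz inequality at each vertex therefore gives
\[
|E_\xi F|_*^2\le2q\,\xi^2\,|\chi|_*^2\le4q^3\xi^2 .
\]
Also $\Lip(F)\le q$. Apply Proposition \ref{pro:main} with $\kappa=2q^{3/2}$.
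\end{proof}

\begin{remark}
If $F$ is linear, the squared length $D$ of an edge under $E_\xi F$ depends only on the direction of the edge. Then $D\circ H_a$ is a linear combination of the $A_j$, and its norm is at most $\xi^2\Lip(F)^2$. So one may take $\kappa=\Lip(F)$, and Proposition \ref{pro:main} recovers Spencer's bound $O(\log n)$. Nonlinearity enters our estimate only through the factor $\sqrt{\log n}$ in Theorem \ref{thm:commutator}(a).
\end{remark}

\subsection{The multilinear extension and partial colorings}\label{sec:partial}

For a locally Lipschitz map $G$ from an open subset of $\R^n$ to $\R^N$, the Jacobian $JG=\det(DG^\top DG)^{1/2}$ is defined almost everywhere. When $G$ is linear, the following lemma is Vaaler's theorem \cite{Vaaler}. The proof combines the standard Borsuk--Ulam and Crofton argument for waists with the transport map used in \cite{Klartag}.

\begin{lemma}\label{lem:vaaler}
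Let $N\ge n$, and let $G:\R^n\to\R^N$ be odd and Lipschitz. If $U=\{z:\|G(z)\|_\infty<1\}$ is bounded, then $\int_UJG\ge2^n$.
\end{lemma}

\begin{proof}
Let $\eta:(-1,1)\to\R$ be the inverse of $y\mapsto\sqrt{2/\pi}\int_0^ye^{-s^2/2}ds$. It is odd, and $\eta'=\sqrt{\pi/2}\,e^{\eta^2/2}$. Define $Y=(\eta(G_i))_{i=1}^N$ on $U$. This map is odd and locally Lipschitz, and $\|Y\|_2\to\infty$ at $\partial U$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:jacobian}
JY\le(\pi/2)^{n/2}\,e^{\|Y\|_2^2/2}\,JG .
\end{equation}

For $r>0$, let $\Sigma_r=\{y\in Y(U):\|y\|_2=r\}$. The set $U_r=\{z\in U:\|Y(z)\|_2<r\}$ is a bounded symmetric open neighborhood of $0$. Its closure lies in $U$, and $\|Y\|_2=r$ on its boundary. By Borsuk's theorem, every odd continuous map $\partial U_r\to\R^{n-1}$ has a zero. Thus $\Sigma_r$ meets every linear subspace of codimension $n-1$, and by symmetry it does so in at least two points.

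For almost every $r$, the set $\Sigma_r$ is countably $(n-1)$-rectifiable. The spherical Crofton formula states that the Hausdorff measure $\mathcal H^{n-1}$ of such a set is proportional to the mean number of its points in a uniformly random subspace of codimension $n-1$. A great $(n-1)$-sphere has exactly two such points almost surely. Hence
\[
\mathcal H^{n-1}(\Sigma_r)\ge r^{n-1}\mathcal H^{n-1}(\mathbb S^{n-1}).
\]
The area and coarea formulas now give
\[
\int_Ue^{-\|Y\|_2^2/2}JY\ge\int_{Y(U)}e^{-\|y\|_2^2/2}\,d\mathcal H^n\ge\int_0^\infty e^{-r^2/2}\,\mathcal H^{n-1}(\Sigma_r)\,dr\ge(2\pi)^{n/2}.
\]
(See \cite[Section 3.2]{Federer} for these three formulas.) Together with \eqref{eq:jacobian}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
The map $F^M$ is odd. Its $j$-th partial derivative is an average of vectors $\pm\frac12(F(x)-F(x^j))$, so it has Euclidean norm at most $\frac12$.

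Let $\Pi:\R^n\to[-1,1]^n$ truncate each coordinate to $[-1,1]$. Put $t=e/(2\varepsilon)$. For $R>1$, define
\[
G(z)=\Big(\frac zR,\ \frac{F^M(\Pi z)}t\Big)\in\R^{n+m}.
\]
This map is odd and Lipschitz, and $U=\{\|G\|_\infty<1\}$ is contained in $(-R,R)^n$. Let $\theta$ be the indicator function of $(-1,1)$. By Hadamard's inequality,
\[
JG(z)\le\prod_{j=1}^n\Big(\frac1R+\frac{\theta(z_j)}{2t}\Big)\qquad\text{almost everywhere.}
\]

Suppose that $\sum_j\theta(z_j)>\varepsilon n$ for every $z\in U$. Then Lemma \ref{lem:vaaler} gives
\[
2^n\le e^{-\varepsilon n}\Big(\int_{-R}^Re^{\theta(s)}\Big(\frac1R+\frac{\theta(s)}{2t}\Big)ds\Big)^n\le2^ne^{-\varepsilon n}\Big(1+\varepsilon+\frac eR\Big)^n .
\]
Since $1+\varepsilon<e^\varepsilon$, this is false for large $R$. For such $R$, some $z\in U$ has at most $\varepsilon n$ coordinates in $(-1,1)$, and $p=\Pi z$ is the required point.
\end{proof}

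\section{Applications}\label{sec:applications}

\subsection{Consensus halving with non-additive valuations}

\begin{cor}\label{cor:halving}
Let $M$ be a set of $n$ items. Let $v_1,\dots,v_m:2^M\to\R$ satisfy
\begin{equation}\label{eq:marginal}
\sum_{i=1}^m\big(v_i(S\cup\{j\})-v_i(S)\big)^2\le1\qquad\text{for all }S\subset M,\ j\in M\setminus S .
\end{equation}
\begin{enumerate}[(a)]
\item There exists $S\subset M$ with $|v_i(S)-v_i(M\setminus S)|\le2\ell_n^{3/2}$ for all $i$.
\item For every $\varepsilon\in(0,1)$ there is a random set $S$ with $|\mathbb Ev_i(S)-\mathbb Ev_i(M\setminus S)|\le e/\varepsilon$ for all $i$. Its items are included independently, and all but at most $\varepsilon n$ items are included with probability $0$ or $1$.
\end{enumerate}
\end{cor}

\begin{proof}
Identify $M$ with $\{1,\dots,n\}$, and put $S_x=\{j:x_j=1\}$. The map with coordinates $F_i(x)=\frac12\big(v_i(S_x)-v_i(S_{-x})\big)$ is odd. By \eqref{eq:marginal} and the triangle inequality, $\Lip(F)\le1$. Apply Theorems \ref{thm:main} and \ref{thm:partial}.
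\end{proof}

No monotonicity or submodularity is assumed. Condition \eqref{eq:marginal} is imposed on each set $S$ separately. It is therefore much weaker than a bound on $\sum_i\max_S(v_i(S\cup\{j\})-v_i(S))^2$. In the examples below the latter sum can be arbitrarily large, because one edge may affect many different counts, depending on the other edges.

\subsection{Splitting graphs and hypergraphs}

Let $(V,E)$ be a hypergraph, and let $E_v$ be the set of edges that contain $v$. For each vertex $v$, let $\tau_v$ be any map from the subsets of $E_v$ to a common set of \emph{types}. For instance, the type may be a weighted degree, or the isomorphism class of the link of $v$. For $S\subset E$, let $N_\sigma(S)$ be the number of vertices $v$ with $\tau_v(S\cap E_v)=\sigma$.

\begin{pro}
If $E$ consists of $n$ edges of size at most $r$, then there exists $S\subset E$ such that
\[
|N_\sigma(S)-N_\sigma(E\setminus S)|\le8r^{3/2}\ell_n\qquad\text{for every type }\sigma .
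\]
\end{pro}

\begin{proof}
Adding or removing one edge changes the types of at most $r$ vertices. So it changes the vector $(N_\sigma(S))_\sigma$ by at most $2r$ in the $\ell^1$-norm. Apply Theorem \ref{thm:integer} to $F_\sigma(x)=N_\sigma(S_x)-N_\sigma(S_{-x})$ with $q=4r$.
\end{proof}

The statistics need not be local.

\begin{pro}
The edges of any graph with $n$ edges can be colored red and blue so that the following holds for every connected graph $\Gamma$. The numbers of components isomorphic to $\Gamma$ in the red and in the blue spanning subgraph differ by at most $15\ell_n$.
\end{pro}

\begin{proof}
Adding an edge destroys at most two components and creates one. Hence Theorem \ref{thm:integer} applies with $q=6$, and $6^{3/2}<15$.
\end{proof}

The linear theorem \cite{GFL} and Theorem \ref{thm:partial} lead to the question that we have left open.

\vspace{0.16cm}

\textbf{Problem}: Is $\sup_nK(n)$ finite?

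\end{document}
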